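\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\soft}{\mathrm{soft}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Computing Equilibria in Weighted Anonymous Games}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a weighted anonymous game every strategy of each of $n$ players carries an integer weight between $0$ and $W$, and a player's utility is an arbitrary function of her own strategy and of the total weight. The standard approximation schemes for anonymous games search a cover of the possible distributions of the total, and such a cover can need size exponential in $W$. We give a deterministic algorithm that, for any fixed number of strategies and any fixed $\epsilon$, finds an $\epsilon$-approximate Nash equilibrium in time $n^{O(1)}\cdot W^{O((\log\log W)^2)}$. The main tool is a new sparse fixed point theorem, proved by Morse theory. We also show that, under the Exponential Time Hypothesis for PPAD, no such algorithm exists for well-supported equilibria, even with two strategies.
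\end{abstract}

\section{Introduction}

Should you send your job to the department's cluster tonight? That depends on what your colleagues do, but counting them will not help, since one of them runs jobs a thousand times larger than the rest. What you need to know is the {\em total load}. The same is true of a firm deciding whether to enter a market, a shareholder deciding whether to vote, and a donor deciding whether to give. In each case the players have few strategies, each strategy adds some weight to a common total, and every player has her own opinion of each possible total. We call these {\em weighted anonymous games}; economists know them as aggregative games. We assume nothing about the utilities. They need not be monotone or continuous, and one unit of weight may change them completely.

When all players weigh the same we have the anonymous games, whose complexity is now well understood. Daskalakis and Papadimitriou gave a PTAS for two strategies \cite{DP07} and then for any fixed number \cite{DP08}. The dependence on $1/\epsilon$ was later made quasi-polynomial \cite{DDKT,DKS}, and error $n^{-c}$ can be reached in polynomial time for every $c<1$ \cite{CDS}. Exponentially small error is PPAD-complete \cite{CDO}, even with two strategies \cite{Liu}. Liu \cite{Liu} and Cheng \cite{Cheng} have recently ruled out an FPTAS, assuming that PPAD is sufficiently hard.

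How much of this tractability survives when the players have different sizes? The approximation schemes above extend to a few {\em types} of players, but there can be as many types as there are weights. The obstacle lies in the method, which searches a cover, in total variation distance, of all distributions of the total. Suppose that each player either stays out or adds her weight, and that the weights are the integers in $(W/2,W]$. A total in that range identifies a single player. This event can have constant probability, and the conditional distribution can be anything. So every cover of small constant radius has $2^{\Omega(W)}$ members, and for $W\approx n$ it is no help.

Other results treat the two extremes. If the utilities are Lipschitz and no player can move the aggregate by much, there are efficient algorithms \cite{KeMa,CKRW}, with an error that grows with the largest influence of a player. If the number of strategies is unbounded, two players can simulate any bimatrix game, and there is no PTAS under the Exponential Time Hypothesis for PPAD \cite{Tullock,Rub}. For few strategies, arbitrary utilities and weights as large as $n$, we know of no subexponential algorithm in the literature.

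{\em We show that weights add very little to the cost of approximating an equilibrium.} For a fixed number of strategies and fixed $\epsilon$, our algorithm (Theorem~\ref{thm:main}) runs in time
$$n^{O(1)}\cdot W^{O((\log\log W)^2)}.$$
This is polynomial for $W\le n^{1/(\log\log n)^2}$. For larger weights it falls short of polynomial by the doubly logarithmic factor in the exponent. Weights may also be vectors, so the approximation schemes of \cite{DP07,DP08}, with types, are special cases, although for those our dependence on $\epsilon$ is worse than that of \cite{DDKT,DKS}.

The algorithm does not approximate a given equilibrium. It relies on the existence of a special equilibrium with a short description, and this comes from our second result, a sparse fixed point theorem (Theorem~\ref{thm:sparse}). Suppose that a player has an $m\times M$ payoff matrix, and that her opponent reacts to her mixed strategy in an arbitrary continuous way. We prove that she has a strategy with support $O(\log m\log M/\epsilon^2)$ that is an $\epsilon$-best response to the reaction it causes. Sampling, as in \cite{LMM}, does not give this, because the opponent would react to the sample.

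Finally, the rounding of \cite{DP07} preserves supports, so it finds {\em well-supported} equilibria. We show that with weights this stronger goal is as hard as approximating equilibria of bimatrix games (Theorem~\ref{thm:hard}). Under the Exponential Time Hypothesis for PPAD it therefore needs time $W^{\log^{1-o(1)}W}$, and no support-preserving method can match our bound.

\subsection{Definitions and Notation}

A {\em weighted anonymous game} has players $p\in[n]$ and strategies $i\in[s]$, where $s\ge2$. Strategy $i$ of player $p$ has a weight $w^p_i\in\{0,\ldots,W\}^k$, where $W\geq 1$. The {\em total} of a pure profile $a$ is $\sum_p w^p_{a_p}$. If $p$ plays $i$ and the total is $h$, she receives $u^p_i(h)\in[0,1]$. The utilities are given as a table of $N=ns(nW+1)^k$ rational numbers, and running times omit a polynomial in their bit length. We set $u^p_i=0$ on the rest of $\Z^k$. Anonymous games are the case in which $k=s$ and $w^p_i$ is the $i$-th unit vector. We write
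$$L=\lceil k\log_2(2kW)\rceil .$$

Let $\Delta_r$ be the simplex of distributions on $[r]$. In a mixed profile $x\in(\Delta_s)^n$ the players choose independently, and $U^p_i(x)$ is the expected utility of $p$ when she plays $i$ and the others follow $x$. Her {\em regret} is $\max_iU^p_i(x)-\sum_ix^p_iU^p_i(x)$. The profile is an {\em $\epsilon$-approximate Nash equilibrium} if all regrets are at most $\epsilon$. It is {\em $\epsilon$-well-supported} if $x^p_i>0$ implies $U^p_i(x)\ge\max_jU^p_j(x)-\epsilon$.

We write $\TV$ for total variation distance, $\Ent$ for entropy and $I$ for mutual information, with natural logarithms. Pinsker's inequality says that relative entropy is at least $2\,\TV^2$.

\section{A Sparse Fixed Point Theorem}

In the following statement $q$ is the strategy of the sparse player and $\mu$ is the reaction of her opponent. The variable $z$ stands for any other players who must reach a fixed point at the same time. The payoff matrix may depend on a few parameters $\theta$.

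\begin{theorem}\label{thm:sparse}
Let $m\ge3$, $M\ge2$, $D\ge0$ and $0<\eta<1$, and let $Z\subset\R^e$, $e\ge 1$, be nonempty, compact and convex. Let
$$A:\R^D\to[0,1]^{m\times M}\qquad\text{and}\qquad(\mu,\theta,G):\Delta_m\times Z\to\Delta_M\times\R^D\times Z$$
be continuous. Then there is a point $(q,z)$ at which, with $P=A(\theta)\mu$,
\begin{enumerate}
\item $G(q,z)=z$;
\item $P_j\ge\max_{l}P_l-\eta$ for every $j\in\supp(q)$;
\item $|\supp(q)|\le 41\,\eta^{-2}\ln m\ln M+D+2$.
\end{enumerate}
\end{theorem}

The bound depends neither on $e$ nor on any modulus of continuity. We first show that the set of reactions against which a given support fails has no homology in high dimensions. Bounding homology through a Morse index is the method of Andreotti and Frankel \cite{AF}. We then turn this into a small support, in the spirit of the topological Helly theorem of Kalai and Meshulam \cite{KaMe}, and remove $z$ by a chain-level form of Dold's transfer \cite{Dold}. All chains and homology groups have coefficients modulo~$2$.

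\begin{proof}
Let $\zeta=\eta/9$. By mollifying, replace $A$ with a smooth function that has entries in $[0,1]$ and is within $\zeta$ of $A$, entrywise, on the image of $\theta$. Replace $\mu$ with $(1-\zeta)\mu+\zeta\cdot\text{uniform}$. Each $P_j$ moves by at most $2\zeta$, so it suffices to prove item~2 for the new maps with $5\zeta$ in place of $\eta$.

Now $F=(\mu,\theta)$ has compact image $C$ in the manifold $X=\Delta_M^\circ\times\R^D$, where $\Delta_M^\circ$ is the open simplex. Regard $P$ as a function on $X$. For nonempty $\sigma\subseteq[m]$ let $\gap_\sigma=\max_{l\in[m]}P_l-\min_{j\in\sigma}P_j$. Put
$$\alpha=\frac{\ln m}{\zeta},\qquad\beta=\frac{\ln M}{\zeta},\qquad d=\lfloor\alpha\beta/2\rfloor+D.$$
We shall find a solution with support at most $d+2$, which gives item~3.

\begin{lemma}\label{lem:morse}
There are open sets $\Omega_\sigma\subseteq X$, increasing in $\sigma$, such that
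{\rm(a)} $\gap_\sigma>\zeta$ on $\Omega_\sigma$;
{\rm(b)} every point of $C$ with $\gap_\sigma>5\zeta$ lies in $\Omega_\sigma$;
{\rm(c)} $H_r(\Omega_\sigma)=0$ for all $r>d$.
\end{lemma}

\begin{proof}
Define
$$\phi_\sigma=\frac1\alpha\ln\sum_{l\in[m]}e^{\alpha P_l}+\frac1\alpha\ln\sum_{j\in\sigma}e^{-\alpha P_j}+\frac{\Ent(\mu)}{\beta}+\chi,
\qquad
\chi=\kappa\Big(\sum_{\omega}\ln\mu_\omega-\|\theta\|_2^2\Big)-\frac\zeta3+\ell(\mu,\theta).$$
Here $\kappa>0$ is so small that the first term of $\chi$ is at least $-\zeta/3$ on $C$. The function $\ell$ is linear, and so small that $\chi\le0$ on $X$ and $\chi\ge-\zeta$ on $C$. By Sard's theorem, applied to the gradients, we can choose $\ell$ so that no $\phi_\sigma$ has a degenerate critical point. Let $\Omega_\sigma=\{\phi_\sigma>4\zeta\}$. These sets increase with $\sigma$. Since
$$\gap_\sigma\le\phi_\sigma-\chi\le\gap_\sigma+3\zeta,$$
they satisfy (a) and (b). Moreover, every set $\{\phi_\sigma\ge c\}$ is compact, because of the first term of $\chi$.

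Fix $\theta$ and consider the Hessian of $\phi_\sigma$ with respect to $\mu\in\R^M_{>0}$. Each of the first two terms contributes $\alpha$ times the covariance matrix of a random row of $A(\theta)$. Their sum $\Sigma$ is positive semidefinite, with diagonal entries at most $\alpha/2$. The other terms contribute a matrix that is at most $-\beta^{-1}\mathrm{diag}(1/\mu_\omega)$. Multiplying on both sides by $T=\mathrm{diag}(\sqrt{\mu_\omega})$, we see that the Hessian is congruent to a matrix that is at most $T\Sigma T-\beta^{-1}\mathrm{Id}$. But
$$\mathrm{trace}(T\Sigma T)=\sum_\omega\mu_\omega\Sigma_{\omega\omega}\le\alpha/2,$$
so at most $\alpha\beta/2$ eigenvalues of $T\Sigma T$ exceed $1/\beta$. Letting $\theta$ vary adds at most $D$ dimensions. Hence any tangent subspace of $X$ on which the Hessian of $\phi_\sigma$ is positive definite has dimension at most $d$.

The function $-\ln(\phi_\sigma-4\zeta)$ on $\Omega_\sigma$ therefore has compact sublevel sets, and its critical points are nondegenerate of index at most $d$. A manifold with such a function has the homotopy type of a CW complex with one cell for each critical point, of dimension equal to the index \cite[Theorem~3.5]{Milnor}. This proves (c).
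\end{proof}

Suppose that there is no solution with support at most $d+2$. Identify each $\sigma$ with the face of $\Delta_m$ that it spans.

\begin{lemma}\label{lem:chain}
There is a chain map $\tau$ from the simplicial chains of $\Delta_m$ to the singular chains of $X$ such that each $\tau(\sigma)$ lies in $\Omega_\sigma$, and each vertex is mapped to an odd number of points.
\end{lemma}

\begin{proof}
Let $B$ be a cube centered at the origin with $Z$ in its interior. Extend $F$ and $G$ to $\Delta_m\times B$ by first projecting $z$ onto $Z$, and let $g(q,z)=z-G(q,z)$. All zeros of $g$ have $z\in Z$. If $|\sigma|\le d+2$, our supposition and (b) show that $F$ maps the zeros of $g$ in $\sigma\times B$ into $\Omega_\sigma$. These zeros form a compact set. We can therefore triangulate the polytope $\Delta_m\times B$ so finely that, for each such $\sigma$, every simplex of $\sigma\times B$ that contains a zero of $g$ is mapped by $F$ into $\Omega_\sigma$. Order the vertices of the triangulation, and write $[Y]$ for the sum of the top-dimensional simplices of a subcomplex $Y$.

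Take a singular cocycle that represents the generator of $H^e(\R^e,\R^e\setminus\{0\})$, and let $\gamma$ be its pullback by $g$. It vanishes on every simplex that contains no zero of $g$. For $|\sigma|\le d+2$ define, using the cap product,
$$\tau(\sigma)=F_\#\big([\sigma\times B]\frown\gamma\big).$$
This chain has dimension $|\sigma|-1$. Only simplices containing a zero of $g$ contribute, so it lies in $\Omega_\sigma$. We have $\partial[\sigma\times B]=[\partial\sigma\times B]+[\sigma\times\partial B]$, and $\gamma$ is a cocycle that vanishes on $\sigma\times\partial B$. Hence $\partial\tau(\sigma)=\tau(\partial\sigma)$. If $\sigma$ is a vertex $q$, the parity of $\tau(\sigma)$ is the degree modulo $2$ of $g(q,\cdot):(B,\partial B)\to(\R^e,\R^e\setminus\{0\})$. This degree is $1$, because $z-\lambda G(q,z)\neq0$ for $z\in\partial B$ and $0\le\lambda\le1$.

We treat the larger faces in order of size. If $|\sigma|\ge d+3$, then $\tau(\partial\sigma)$ is a cycle in $\Omega_\sigma$ of dimension $|\sigma|-2>d$. By (c) it bounds a chain in $\Omega_\sigma$, which we take as $\tau(\sigma)$.
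\end{proof}

Let $\psi:X\to\Delta_m$ be the continuous map with $\psi_j$ proportional to $\max\{0,P_j-\max_lP_l+\zeta\}$. By (a), it maps $\Omega_\sigma$ into
$$E_\sigma=\{q\in\Delta_m: q_j=0\text{ for some }j\in\sigma\}.$$
These sets increase with $\sigma$, and $E_{[m]}=\partial\Delta_m$. If $\sigma\neq[m]$, then $E_\sigma$ is star-shaped about any vertex outside $\sigma$, and so is acyclic.

The cyclic shift of coordinates, $q\mapsto(q_{j-1})_j$, also maps each proper face $\sigma$ into $E_\sigma$, since some $j\in\sigma$ has $j-1\notin\sigma$ (modulo $m$). Two augmentation-preserving chain maps with a common acyclic carrier are chain homotopic \cite[\S13]{Munkres}. So $\psi_\#\tau$ and the shift induce the same map on the homology of the sphere $\partial\Delta_m$. The shift is a homeomorphism and preserves the fundamental class. But $\psi_\#\tau$ sends the fundamental cycle to the boundary of $\psi_\#\tau([m])$, which is a chain in $E_{[m]}=\partial\Delta_m$. This contradiction proves the theorem.
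\end{proof}

\section{Approximate Nash Equilibria}

\begin{theorem}\label{thm:main}
A deterministic algorithm finds an $\epsilon$-approximate Nash equilibrium of any weighted anonymous game in time
$$N^{O(1)}\cdot 2^{O(s^3\epsilon^{-5}L\log^2(2L))},$$
where the implied constants are absolute. At most $(2L/\epsilon)^{O(1)}$ players randomize in this equilibrium.
\end{theorem}

For $k=1$ we have $L=\lceil\log_22W\rceil$, which gives the bound in the introduction. We may assume that $1/\epsilon$ is an integer, and we set
$$\eta=\frac{\epsilon}{16},\qquad\delta=\frac{\eta}{27L^2}.$$

\subsection{Two Lemmas}

A {\em core} is a set of $K\ge1$ players, each with a designated pair of strategies. The remaining players are the {\em crowd}. In a {\em trembling profile} of the core, each core player draws an {\em intention} from some distribution $\xi^p\in\Delta_s$. With probability $1-\eta$ she plays it, and with probability $\eta$ she {\em trembles} and plays a uniformly random member of her pair. Let $Y$ be the total weight of the core, and let $Y_{-c}$ omit the core player $c$. The profile is {\em smooth} if
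\begin{equation}\label{eq:smooth}
\TV\big(Y_{-c},\;Y_{-c}+w^p_i-w^p_j\big)\le\delta
\end{equation}
for all core players $c$, crowd players $p$ and strategies $i,j$. The same inequality then holds for $Y$. If some trembling profile violates (\ref{eq:smooth}), we may {\em enlarge} the core by adding $p$ with the pair $\{i,j\}$.

\begin{lemma}\label{lem:grow}
A core obtained from a single player by enlargements has $K\le(2L/\epsilon)^{O(1)}$ players.
\end{lemma}

\begin{lemma}\label{lem:list}
For such a core we can compute, within the time bound of Theorem~\ref{thm:main}, a list of trembling profiles that has a member $\hat x$ with the following property. If $\hat x$ is smooth, then some pure profile of the crowd completes it to an $\epsilon$-approximate Nash equilibrium.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with one player and any pair of her strategies, and compute the list. For each member, and each possible total $h\in\{0,\ldots,nW\}^k$ of the crowd, we test for a completion as follows.

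The laws of $Y$ and of all $Y_{-c}$ are computed by convolution. Together with $h$ they determine the regrets in the core, and we check that these are at most $\epsilon$. If a crowd player $p$ plays $i$, then strategy $j$ would give her $\E\,u^p_j(Y+h-w^p_i+w^p_j)$. So we can list the strategies $i$ that leave her with regret at most $\epsilon$. Dynamic programming over partial sums decides whether the crowd can choose such strategies with total $h$. The test is exact and takes time polynomial in $N$ and in the bit length of the member.

If a test succeeds, we output the equilibrium. Otherwise, by Lemma~\ref{lem:list}, some member of the list is not smooth. We find one, enlarge the core, and repeat. Lemma~\ref{lem:grow} bounds both the number of rounds and the number of players who randomize.
\end{proof}

\noindent{\bf Remark:} The core is small, but searching it directly is too slow. A grid fine enough to preserve the law of $Y$ has $2^{\mathrm{poly}(L)}$ points. A coarser approximation can preserve the few utilities of the core, but it need not preserve the $ns$ utilities of the crowd.

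\medskip\noindent{\bf Proof Technique:} Lemma~\ref{lem:grow} holds because each enlargement adds entropy to the total. Trembles were used to make anonymous games Lipschitz in \cite{GT,CDS}, where every player trembles. For Lemma~\ref{lem:list} we describe the crowd by $O(L)$ real coordinates, using the dissociated sets of additive combinatorics \cite{TaoVu}. We later make the crowd pure by a Shapley--Folkman argument, as is done for Lipschitz anonymous games \cite{AzSh}.

Almost all core players will respond to a common {\em forecast} of the law of $Y$. An auxiliary player chooses tests that the forecast fails, and the forecast responds to those tests, as in the min-max arguments of \cite{TTV}. Theorem~\ref{thm:sparse} lets her use few tests, and these form our short description. The only core players who cannot rely on the forecast are those who noticeably affect $Y$. That such pivotal players are few is a principle of \cite{FLP,AlSm}, and we use its information-theoretic form, as in \cite{SW}.

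\subsection{Proof of Lemma \ref{lem:grow}}

Let $v_c$ be the difference between the two weights in the pair of core player $c$. Let $J$ be the random set of players who tremble, and let $T_J=\sum_{c\in J}\varepsilon_cv_c$, where the $\varepsilon_c\in\{0,1\}$ are independent fair bits. Entropies and distances below are computed for fixed $J$. The potential $\Psi=\E_J\,\Ent(T_J)$ lies between $0$ and $k\ln(KW+1)$.

Suppose that (\ref{eq:smooth}) fails for $c$ and $v=w^p_i-w^p_j$. Conditioned on $J$ and on the intentions, $Y_{-c}$ is a translate of $T_{J\setminus c}$. By convexity, $\E_J\TV(T_{J\setminus c},T_{J\setminus c}+v)>\delta$. The event $c\notin J$ is independent of $J\setminus c$ and has probability at least $1/2$. Hence $\E_J\TV(T_J,T_J+v)>\delta/2$.

For a new fair bit $\varepsilon$, Pinsker's inequality gives
$$\Ent(T_J+\varepsilon v)-\Ent(T_J)=I(\varepsilon;T_J+\varepsilon v)\ge\tfrac12\TV(T_J,T_J+v)^2.$$
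The new player trembles with probability $\eta$, so by Jensen's inequality $\Psi$ grows by at least $\eta\delta^2/8$. Therefore
$$(K-1)\,\eta\delta^2/8\le k\ln(KW+1)\le L\,(1+\ln K),$$
and the lemma follows.\qed

\subsection{Proof of Lemma \ref{lem:list}}

For $g\in\R^r$, $r\ge2$, let $\soft(g)\in\Delta_r$ be proportional to $(e^{\lambda g_j})_j$, where $\lambda=(\ln r)/\eta$. We use two standard facts:
\begin{equation}\label{eq:soft}
\ip{g}{\soft(g)}\ge\max_jg_j-\eta,\qquad \TV(\soft(g),\soft(g'))\le\lambda\|g-g'\|_\infty .
\end{equation}
The first holds because $\soft(g)$ maximizes $\ip{g}{\cdot}+\Ent(\cdot)/\lambda$. The second follows by differentiating along the segment from $g$ to $g'$.

\subsubsection*{Coordinates for the crowd.}

Among the differences $w^p_i-w^p_1$ of the crowd players, greedily choose a maximal family $v_1,\ldots,v_D$ whose subset sums are distinct. If $D\geq1$, then $2^D\le(DW+1)^k$, so $D\le L+k\log_2(D/k)\le L+\frac23D$. Thus $D\le3L$.

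Let $\pi(\theta)=\sum_l\theta_lv_l$ for $\theta\in\R^D$. By maximality, there are vectors $c^p_i\in\{-1,0,1\}^D$ with $w^p_i-w^p_1=\pi(c^p_i)$. All of this can be computed in time $N^{O(1)}2^{O(L)}$. Put $h_0=\sum_pw^p_1$ and, for a mixed profile $y$ of the crowd, $\theta(y)=\sum_{p,i}y^p_ic^p_i$, with both sums taken over the crowd. The expected total of the crowd is then $h_0+\pi(\theta(y))$.

Given $\theta\in\R^D$, obtain $\tilde\theta\in\Z^D$ by rounding each coordinate independently, upwards with probability equal to its fractional part. Let $S_\theta=h_0+\pi(\tilde\theta)$. We have $\TV(S_\theta,S_{\theta'})\le\|\theta-\theta'\|_1$. Until the last step of the proof, $S_\theta$ stands in for the total of the crowd. For every player $p$, define
$$f^p_i(\omega)=\E\,u^p_i(\omega+S_\theta),\qquad\omega\in\{0,\ldots,KW\}^k.$$
This is a vector in $[0,1]^M$, where $M=(KW+1)^k$, and it is continuous in $\theta$.

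\subsubsection*{The fixed point.}

The {\em tests} $f_1,\ldots,f_m$ are the $m=2Ks$ vectors $f^p_i$ and $1-f^p_i$ with $p$ in the core. Our variables are a distribution $q\in\Delta_m$, a mixed profile $y$ of the crowd and, for each core player, a {\em correction} $z^p\in\R^s_{\ge0}$ whose sum $|z^p|$ is at most $1-\eta$. They determine $\theta=\theta(y)$ and then
\begin{align*}
\nu&=\soft\Big(\sum_jq_jf_j\Big)&&\text{(the forecast)},\\
b^p&=(1-\eta)\,\soft\big((\ip{f^p_i}{\nu})_{i\in[s]}\big)+\eta\cdot\text{uniform}&&\text{(the default of core player $p$)},\\
\xi^p&=(1-|z^p|)\,b^p+z^p&&\text{(the law of her intention)}.
\end{align*}
Let $\mu$ be the law of $Y$ in the resulting trembling profile, and let $\mu^p_i$ be its law given that $p$ intends $i$. Define the auxiliary payoffs
$$F^p_i=\ip{f^p_i}{\mu^p_i}\ \text{ in the core},\qquad F^p_i=\ip{f^p_i}{\mu}\ \text{ in the crowd}.$$

Let $Z$ be the set of pairs $(y,z)$. The map $G$ adds $F^p$ to each $y^p$, adds $(F^p_i-\ip{b^p}{F^p}-8\eta)_i$ to each $z^p$, and takes the Euclidean projection back onto $Z$. At a fixed point of $G$, each $y^p$ and each $z^p$ maximizes, over its domain, the inner product with the vector added to it.

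Apply Theorem~\ref{thm:sparse} with accuracy $\eta/2$, with the reaction $\frac12(\mu,\nu)\in\Delta_{2M}$, and with the matrix $A(\theta)$ whose $j$-th row is $(f_j,1-f_j)$. Then $P_j=\frac12(1+\ip{f_j}{\mu-\nu})$. From now on $(q,y,z)$ is the resulting point. The support of $q$ has size at most
$$t=\lceil164\,\eta^{-2}\ln m\ln(2M)\rceil+D+2.$$

\begin{claim}\label{cl:fp}
At this point the following hold.
\begin{enumerate}
\item[\rm(a)] For $p$ in the crowd, $y^p$ is supported on maximizers of $F^p$.
\item[\rm(b)] For $p$ in the core, $\max_iF^p_i-\ip{\xi^p}{F^p}\le8\eta$.
\item[\rm(c)] For $p$ in the core and all $i$, $|\ip{f^p_i}{\mu-\nu}|\le2\eta$.
\item[\rm(d)] At most $\rho=\lceil s\ln M/(2\eta^4)\rceil$ core players have $z^p\neq0$.
\end{enumerate}
\end{claim}

\begin{proof}
Part (a) is the fixed point condition. For (b), let $\Gamma=\max_iF^p_i-\ip{b^p}{F^p}$. The correction $z^p$ is supported on maximizers of $F^p$. It is zero if $\Gamma<8\eta$, and has sum $1-\eta$ if $\Gamma>8\eta$. The quantity in (b) equals $(1-|z^p|)\Gamma$, which is at most $8\eta$ in every case.

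For (c), let $\bar f=\sum_jq_jf_j$. By (\ref{eq:soft}), $\ip{\bar f}{\mu-\nu}\le\eta$. By item~2 of Theorem~\ref{thm:sparse},
$$\max_j\ip{f_j}{\mu-\nu}\le\ip{\bar f}{\mu-\nu}+\eta\le2\eta.$$
Since the tests include the complements $1-f^p_i$, this gives (c).

For (d), suppose that $z^p\ne0$, so that $\Gamma\ge8\eta$. Let $\Theta=\max_i\TV(\mu^p_i,\mu)$. By (c), each $F^p_i$ is within $\Theta+2\eta$ of $\ip{f^p_i}{\nu}$. The default $b^p$ is within $2\eta$ of optimal for the latter payoffs. Hence $\Gamma\le2\Theta+6\eta$, and so $\Theta\ge\eta$. Every value of the intention $a_p$ has probability at least $\eta^2/s$. By Pinsker's inequality,
$$I(a_p;Y)\ge2\sum_i\xi^p_i\,\TV(\mu^p_i,\mu)^2\ge2\eta^4/s.$$
The intentions are independent, so $\sum_pI(a_p;Y)\le I(a;Y)\le\ln M$. This proves (d).
\end{proof}

\subsubsection*{The list.}

The law of $S_\theta$ is determined by the vector $h'=h_0+\pi(\lfloor\theta\rfloor)$ and the fractional part $\varphi\in[0,1]^D$ of $\theta$. The entries of $h'$ are integers between $-DW$ and $(n+D)W$. The profile of the core is thus determined by $(h',\varphi,q,z)$. Let $\lambda_1=(\ln M)/\eta$ and $\lambda_2=(\ln s)/\eta$, and take an integer $Q=(sL/\epsilon)^{O(1)}$ with
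$$Q\ge\frac{2K}{\eta}\Big(s+\lambda_2(\lambda_1+1)(D+t)\Big).$$
We enumerate all tuples $(h',\varphi,q,z)$ in which $h'$ is in the above range, $q$ has support at most $t$, at most $\rho$ corrections are nonzero, and all entries of $\varphi,q,z$ are multiples of $1/Q$. For each tuple we compute rational distributions within $\eta/(2K)$ of the $\xi^p$, and put the corresponding trembling profile on the list.

Round the tuple of our fixed point to one of these, moving each entry by at most $1/Q$ and keeping zero entries zero. Each test moves by at most $D/Q$ in every coordinate, and $\bar f$ by at most $(D+t)/Q$. By (\ref{eq:soft}), in total variation, $\nu$ moves by at most $\lambda_1(D+t)/Q$, each $b^p$ by at most $\lambda_2(\lambda_1+1)(D+t)/Q$, and each $\xi^p$ by at most $\eta/(2K)$. Let $\hat x$ be the member of the list for the rounded tuple. Each core player's strategy in $\hat x$ is within $\eta/K$ of her strategy at the fixed point. So the joint law of the core's strategies has moved by at most $\eta$.

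There are at most $N(2D+1)^k$ choices of $h'$. The length of the list is therefore at most
$$N(2D+1)^k\cdot(Q+1)^D\cdot\big(m(Q+1)\big)^t\cdot\big(K(Q+1)^s\big)^\rho
\le N\cdot2^{O((L+t+s\rho)\Lambda)},$$
where $\Lambda=\log(sL/\epsilon)$. Since $k\log L=O(L)$, Lemma~\ref{lem:grow} gives $\ln M=O(L\log(2/\epsilon))$. Hence $t=O(\epsilon^{-2}\Lambda L\log(2/\epsilon))$ and $s\rho=O(s^2\epsilon^{-4}L\log(2/\epsilon))$. The exponent is $O(s^3\epsilon^{-5}L\log^2(2L))$, as required. Each member is computed in time $(N/\epsilon)^{O(1)}2^{O(L)}$.

\subsubsection*{Completing the equilibrium.}

Consider the polytope of crowd profiles $y'$ with $\theta(y')=\theta$ and $\supp(y'^p)\subseteq\supp(y^p)$ for all $p$. Besides one equation per player, it is defined by $D$ equations. At a vertex, therefore, at most $D$ players randomize. Give each of them any strategy in her support. The result is a pure profile $a$ of the crowd with $a_p\in\supp(y^p)$ and $\|\theta(a)-\theta\|_\infty\le2D$. Its total is $h=h_0+\pi(\theta(a))$.

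We always have $\|\theta(a)-\tilde\theta\|_1\le3D^2$, so $h-S_\theta$ is a sum of at most $3D^2$ vectors $\pm v_l$. Each $v_l$ is a difference between two weights of a crowd player. Assume that $\hat x$ is smooth, and let $\hat Y$ be the total of the core under $\hat x$. By the triangle inequality and convexity,
\begin{equation}\label{eq:pure}
\TV\big(\hat Y_{-c}+h,\;\hat Y_{-c}+S_\theta\big)\le3D^2\delta\le\eta
\end{equation}
for each core player $c$, and the same holds for $\hat Y$.

We claim that in the profile $(\hat x,a)$ we have $|U^p_i-F^p_i|\le3\eta$ for all $p$ and $i$. For a crowd player,
$$U^p_i=\E\,u^p_i(\hat Y+h+w^p_i-w^p_{a_p}).$$
Dropping the last two terms changes this by at most $\delta\le\eta$. Replacing $h$ by $S_\theta$ changes it by at most $\eta$, by (\ref{eq:pure}), and so does replacing $\hat Y$ by $Y$. What remains is $F^p_i$. For a core player,
$$U^p_i=\E\,u^p_i(w^p_i+\hat Y_{-p}+h).$$
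The same two replacements change this by at most $2\eta$. The result differs from $F^p_i$ only through her own tremble, which has probability $\eta$.

By Claim~\ref{cl:fp}(a), a crowd player has regret at most $6\eta$. The strategy of a core player is within $2\eta$ of $\xi^p$. By Claim~\ref{cl:fp}(b), her regret is at most $6\eta+2\eta+8\eta=\epsilon$.\qed

\section{Well-Supported Equilibria}

Our core players use bad strategies with small probability. The next result shows that this freedom is needed.

\begin{theorem}\label{thm:hard}
From an $m\times m$ bimatrix game $(R,C)$ with payoffs in $[0,1]$ one can construct, in polynomial time, a weighted anonymous game with $2m+2$ players, $s=2$, $k=1$ and $W=m^{O(1)}$, with the following property. For $\epsilon\le1/10$, each of its $\epsilon$-well-supported equilibria yields, in polynomial time, a $34\epsilon$-well-supported equilibrium of $(R,C)$.
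\end{theorem}

\begin{proof}
There is a player for each row, a player for each column, and a {\em gatekeeper} for each of the two sides. A player who stays out has weight $0$ and receives $1/2$. Let $b=m^2+1$. The weight of entering is $1+ib$ for row $i$ and $b^2$ for the row gatekeeper. It is $b^3(1+jb)$ for column $j$ and $b^5$ for the column gatekeeper. The digits of the total in base $b$ reveal, for each side, the number of entrants, the sum of their indices, and the choice of the gatekeeper.

On entering, the row gatekeeper receives $1$ if some row enters, and $0$ otherwise. On entering, row $i$ receives
$$\frac12+\frac14\Big(\sum_jR_{ij}\,\mathbf{1}[\text{$j$ is the only column to enter}]+\frac12-2\cdot\mathbf{1}[\text{the row gatekeeper enters}]\Big).$$
The column side is symmetric, with $C$ in place of $R$.

In an $\epsilon$-well-supported equilibrium, let row $i$ enter with probability $x_i$, and let $p_0=\prod_i(1-x_i)$. If $p_0>1/2+\epsilon$, the row gatekeeper stays out. Every row then gains at least $1/8$ by entering, so $p_0=0$, a contradiction. If $p_0<1/2-\epsilon$, the gatekeeper enters. Every row then loses at least $1/8$ by entering, so $p_0=1$, again a contradiction. Thus $0.4\le p_0\le0.6$, and every $x_i$ is less than $1$. Exactly one row enters with probability
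$$p_0\sum_i\frac{x_i}{1-x_i}\ge p_0(1-p_0)\ge0.24.$$
Let $y$ be the law of that row given this event, and define $z$ in the same way for the columns.

The gain of row $i$ from entering is $\alpha(Rz)_i/4$ plus a term that does not depend on $i$, where $\alpha\ge0.24$ is the probability that exactly one column enters. This gain is at most $\epsilon$ for all $i$, because $x_i<1$. It is at least $-\epsilon$ when $y_i>0$. So each row in the support of $y$ is within $8\epsilon/\alpha\le34\epsilon$ of a best response to $z$. The same argument applies to the columns.
\end{proof}

The Exponential Time Hypothesis for PPAD states that {\sc End-of-Line} instances of size $r$ require time $2^{\tilde\Omega(r)}$. Under it, for some constant $\epsilon>0$, finding an $\epsilon$-approximate equilibrium of an $m\times m$ game requires time $m^{\log^{1-o(1)}m}$ \cite{Rub}. For inverse polynomial $\epsilon$ that problem is PPAD-hard \cite{CDT}.

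\begin{corollary}
Consider weighted anonymous games with $s=2$, $k=1$ and $W=n^{O(1)}$.
\begin{enumerate}
\item[\rm(a)] Under the Exponential Time Hypothesis for PPAD, there is a constant $\epsilon>0$ for which finding an $\epsilon$-well-supported equilibrium requires time $N^{\log^{1-o(1)}N}$.
\item[\rm(b)] Finding an $\epsilon$-approximate Nash equilibrium is PPAD-hard for inverse polynomial $\epsilon$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) is immediate. For (b), take an $\epsilon^2$-approximate equilibrium. Let each player whose two payoffs differ by more than $\epsilon$ switch to the better strategy. No player moves more than $\epsilon$ of her probability, so the new profile is $(2n+1)\epsilon$-well-supported, and Theorem~\ref{thm:hard} applies.
\end{proof}

\section{Open Problems}

Can the factor $(\log\log W)^2$ be removed? With the weights $w^p_i=(i-1)s^{p-1}$ the total reveals the whole profile. A PTAS for all weights would therefore also answer the question about normal form games with which \cite{DP07} ends. For that special case, sampling already gives the exponent $O(\log\log\log N)$ \cite{BBP}. In our bound, one factor $\log\log W$ comes from the number of tests and the other from the precision of the list.

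Can the dependence on $1/\epsilon$ be made quasi-polynomial for moderate weights, as it is for anonymous games? Finally, our proof of Theorem~\ref{thm:sparse} is homological, and the algorithm finds the sparse point by enumeration. A pivoting rule that visits only sparse strategies might be much faster in practice.

\begin{thebibliography}{99}\small
\bibitem{AlSm} N. Al-Najjar and R. Smorodinsky. Pivotal players and the characterization of influence. {\em J. Economic Theory} 92, 2000.
\bibitem{AF} A. Andreotti and T. Frankel. The Lefschetz theorem on hyperplane sections. {\em Annals of Mathematics} 69, 1959.
\bibitem{AzSh} Y. Azrieli and E. Shmaya. Lipschitz games. {\em Mathematics of Operations Research} 38, 2013.
\bibitem{BBP} Y. Babichenko, S. Barman and R. Peretz. Simple approximate equilibria in large games. {\em EC}, 2014.
\bibitem{CDT} X. Chen, X. Deng and S.-H. Teng. Settling the complexity of computing two-player Nash equilibria. {\em J. ACM} 56, 2009.
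\bibitem{CDO} X. Chen, D. Durfee and A. Orfanou. On the complexity of Nash equilibria in anonymous games. {\em STOC}, 2015.
\bibitem{Cheng} Y. Cheng. Settling the complexity of computing approximate Nash equilibria in anonymous games. arXiv:2612.41106.
\bibitem{CDS} Y. Cheng, I. Diakonikolas and A. Stewart. Playing anonymous games using simple strategies. {\em SODA}, 2017.
\bibitem{Tullock} {\em Computing equilibria in discrete Tullock contests.} arXiv:2612.35232.
\bibitem{CKRW} R. Cummings, M. Kearns, A. Roth and Z. S. Wu. Privacy and truthful equilibrium selection for aggregative games. {\em WINE}, 2015.
\bibitem{DDKT} C. Daskalakis, A. De, G. Kamath and C. Tzamos. A size-free CLT for Poisson multinomials and its applications. {\em STOC}, 2016.
\bibitem{DP07} C. Daskalakis and C. Papadimitriou. Computing equilibria in anonymous games. {\em FOCS}, 2007.
\bibitem{DP08} C. Daskalakis and C. Papadimitriou. Discretized multinomial distributions and Nash equilibria in anonymous games. {\em FOCS}, 2008.
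\bibitem{DKS} I. Diakonikolas, D. Kane and A. Stewart. The Fourier transform of Poisson multinomial distributions and its algorithmic applications. {\em STOC}, 2016.
\bibitem{Dold} A. Dold. The fixed point transfer of fibre-preserving maps. {\em Mathematische Zeitschrift} 148, 1976.
\bibitem{FLP} D. Fudenberg, D. Levine and W. Pesendorfer. When are nonanonymous players negligible? {\em J. Economic Theory} 79, 1998.
\bibitem{GT} P. Goldberg and S. Turchetta. Query complexity of approximate equilibria in anonymous games. {\em WINE}, 2015.
\bibitem{KaMe} G. Kalai and R. Meshulam. A topological colorful Helly theorem. {\em Advances in Mathematics} 191, 2005.
\bibitem{KeMa} M. Kearns and Y. Mansour. Efficient Nash computation in large population games with bounded influence. {\em UAI}, 2002.
\bibitem{LMM} R. Lipton, E. Markakis and A. Mehta. Playing large games using simple strategies. {\em EC}, 2003.
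\bibitem{Liu} Z. Liu. On the limits of anonymity in equilibrium computation. arXiv:2610.16848.
\bibitem{Milnor} J. Milnor. {\em Morse Theory}. Princeton University Press, 1963.
\bibitem{Munkres} J. Munkres. {\em Elements of Algebraic Topology}. Addison-Wesley, 1984.
\bibitem{Rub} A. Rubinstein. Settling the complexity of computing approximate two-player Nash equilibria. {\em FOCS}, 2016.
\bibitem{SW} T. Sugaya and A. Wolitzky. Repeated games with many players. Manuscript, 2026.
\bibitem{TaoVu} T. Tao and V. Vu. {\em Additive Combinatorics}. Cambridge University Press, 2006.
\bibitem{TTV} L. Trevisan, M. Tulsiani and S. Vadhan. Regularity, boosting, and efficiently simulating every high-entropy distribution. {\em CCC}, 2009.
\end{thebibliography}

\end{document}
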